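\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Ku}{\mathcal{K}u}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lk}{Lk}

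\title[Birational Torelli among all uniruled threefolds]{Birational Torelli theorems for quartic threefolds among all uniruled threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the integral Hodge structure of a very general quartic threefold $X$ determines its birational class among all smooth projective uniruled threefolds. With rational coefficients exactly one further family appears, formed by the Jacobian fibrations of the projections of $X$ from its lines. As applications, a uniruled threefold is birational to $X$ if its derived category consists of the Kuznetsov component of $X$ and exceptional objects, or if it is stably birational to $X$ and has the same third Betti number.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A Torelli theorem compares two members of one family of varieties. Birational geometry does not respect families. By Clemens and Griffiths \cite{CG}, the intermediate Jacobian $J(X)$ of a rationally connected threefold is a birational invariant up to Jacobians of curves, and the Kuznetsov component $\Ku(X)$ is expected to behave similarly. One would like to know how complete these invariants are when the threefold compared with $X$ is arbitrary.

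\subsection{Torelli theorems outside a fixed family}
Jacovskis, Lin, Liu and Zhang \cite{JLLZ} ask whether $\Ku(X)$ determines the birational class of $X$. They prove that it does among general Gushel--Mukai threefolds. They also describe the fibers of the categorical period map, in parallel with a conjecture of Debarre, Iliev and Manivel \cite{DIM} on the classical period map. We study the same problems with no restriction on the family of the second threefold.

\begin{question}\label{question}
Let $X$ be a prime Fano threefold.
\begin{enumerate}
\item Does $J(X)$, or $\Ku(X)$, determine the birational class of $X$ among all uniruled threefolds?
\item Which uniruled threefolds have intermediate Jacobian isogenous to $J(X)$?
\end{enumerate}
\end{question}

Uniruled threefolds are birationally unbounded, and the singular Fano threefolds produced by the minimal model program are not classified. So the question cannot be settled by going through a known list of families.

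\subsection{Main Results}

\subsubsection{Birational Torelli among all uniruled threefolds}
We answer Question \ref{question} for very general quartics.

\begin{theorem}\label{thm-integral}
Let $X\subset\PP^4$ be a very general quartic threefold and $Y$ a smooth projective uniruled threefold. If $H^3(Y,\ZZ)\cong H^3(X,\ZZ)$ as Hodge structures, then $Y$ is birational to $X$.
\end{theorem}

The isomorphism need not preserve the intersection forms. It is an isomorphism of the full cohomology groups, so it forces $H^3(Y,\ZZ)$ to be torsion free.

\subsubsection{The fiber of the period map}
For a line $\ell\subset X$, projection from $\ell$ is a fibration $\Bl_\ell X\to\PP^2$ in plane cubics. Let $X_\ell$ be a smooth projective model of its Jacobian fibration.

\begin{theorem}\label{thm-rational}
Let $X$ be a very general quartic threefold and $Y$ a smooth projective uniruled threefold with $H^3(Y,\QQ)\cong H^3(X,\QQ)$ as Hodge structures. Then exactly one of the following holds:
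\begin{enumerate}
\item $H^3(Y,\ZZ)$ is torsion free, and $Y$ is birational to $X$;
\item $H^3(Y,\ZZ)$ has torsion, and $Y$ is birational to $X_\ell$ for a line $\ell\subset X$.
\end{enumerate}
The second case occurs for every general line $\ell$.
\end{theorem}

\subsubsection{Kuznetsov components and stable birational equivalence}
For a quartic threefold, $\Ku(X)=\langle\oh_X\rangle^\perp\subset\mathrm D^b(X)$.

\begin{theorem}\label{thm-categorical}
Let $X$ be a very general quartic threefold and $Y$ a smooth projective uniruled threefold. Suppose that $\mathrm D^b(Y)=\langle\mathcal A,E_1,\dots,E_n\rangle$, where the $E_i$ are exceptional and there is an equivalence $\mathcal A\simeq\Ku(X)$ of Fourier--Mukai type. Then $Y$ is birational to $X$.
\end{theorem}

Voisin \cite{Vo} proved that a smooth projective variety stably birational to $X$ has $b_3\geq b_3(X)=60$. For threefolds attaining this bound we obtain Zariski cancellation.

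\begin{theorem}\label{thm-stable}
Let $X$ be a very general quartic threefold. A smooth projective threefold $Y$ which is stably birational to $X$ and has $b_3(Y)=60$ is birational to $X$.
\end{theorem}

\begin{remark}
The analogue of Theorem \ref{thm-integral} is false for a cubic threefold. Its intermediate Jacobian is the Prym variety of a double cover of a plane quintic $\Delta$. Realize $\Delta$ as a nodal plane curve of degree at least $12$ and blow up the nodes. The same double cover defines a standard conic bundle over this surface with the same intermediate Jacobian, and by \cite{Sa} it is not birational to the cubic. We do not treat Gushel--Mukai threefolds, non-uniruled $Y$, or cancellation with $b_3(Y)>60$.
\end{remark}

\subsection{Methods}
We run the minimal model program on $Y$ and deform the outcome along with $X$. Conic bundles are excluded by degenerating $X$ to the Burkhardt quartic. Del Pezzo fibrations are excluded by a strengthening of Donagi's symmetrizer lemma. This leaves a Fano threefold with arbitrary terminal singularities.

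We bound the number of moduli of such a threefold in terms of its Hodge numbers, genus and basket. The $45$ moduli of $X$ then force it to have at least three anticanonical sections. Each section $s$ gives a rational $3$-form $1/s$. Differentiating its periods gives a symmetrizer of the Jacobian ring of $X$, hence a linear form on $\PP^4$. In this way the anticanonical system of the unknown threefold becomes a linear system of hyperplane sections of $X$. Comparing the two families of surfaces shows that this system is either complete or the net through a line of $X$.

\subsection{Related Work}
\subsubsection{Torelli theorems}
Generic Torelli for quartic threefolds is due to Donagi \cite{Do}. Voisin \cite{Vo} gave the version up to isogeny, and deduced that a smooth \emph{quartic} stably birational to a very general one is isomorphic to it. We use her results in the last steps of our proofs. For categorical Torelli theorems within a fixed family, see \cite{JLLZ,BP,LZ}.

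\subsubsection{Sources of the techniques}
The symmetry of the derivatives of a $3$-form is the cubic condition of Donagi and Markman \cite{DM}. Iliev and Manivel \cite{IM} studied it for Fano threefolds containing a fixed K3 surface. Theorem \ref{thm-moduli} extends, as an inequality, a formula of Brown and Fatighenti \cite{BF} for quasismooth Fano threefolds with a K3 anticanonical divisor. Our use of the Burkhardt quartic follows the idea of Engel, de Gaay Fortman and Schreieder \cite{EGFS} of reading properties of an intermediate Jacobian from the vanishing cycles of a very nodal degeneration. The Brauer class on $X_\ell$ is an instance of the Ogg--Shafarevich theory of Dolgachev and Gross \cite{DG}.

\subsection{Notation and conventions}
\begin{itemize}
\item We work over $\CC$. Cohomology has rational coefficients unless indicated.
\item For a quartic $X$ we put $V=H^3(X,\QQ)$. The monodromy group of $V$ is Zariski dense in the symplectic group, so $V$ is a simple Hodge structure for very general $X$.
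\item A \emph{$\QQ$-Fano threefold} is a terminal $\QQ$-factorial Fano threefold of Picard number one.
\item If $Y$ is a projective threefold with isolated singularities, then $IH^3(Y)=\gr^W_3H^3(Y)$. This equals $\gr_3^WH^3_c(U)$ for every open $U\subset Y$ with complement of dimension at most one.
\item Bases of families are shrunk and replaced by \'etale covers without comment.
\end{itemize}

\subsection{Organization of the paper}
Section \ref{sec-quartic} collects facts about quartics and constructs $X_\ell$. Section \ref{sec-fibrations} reduces the problem to $\QQ$-Fano threefolds, and Section \ref{sec-moduli} bounds their moduli. Section \ref{sec-compare} compares their anticanonical divisors with hyperplane sections of $X$. Section \ref{sec-torelli} proves the main theorems. Appendix \ref{appendix} proves the symmetrizer lemma.

\section{Quartic threefolds and their Jacobian fibrations}\label{sec-quartic}

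In this section, $X=\{F=0\}\subset\PP^4$ is a general quartic.

\subsection{The Jacobian ring}
Let $P=\CC[x_0,\dots,x_4]$, let $I(F)$ be the Jacobian ideal, and put $R=P/I(F)$. Then $V^{2,1}=R_3$ has dimension $30$, $V^{1,2}=R_7$, and the tangent space to moduli is $R_4$, of dimension $45$. Up to nonzero constants, the differential of the period map and the polarization are given by multiplication in $R$, whose socle is $R_{10}$ \cite{CaG}.

For a subspace $W\subset R_3$, call a linear map $\beta\colon W\to R_d$ \emph{symmetric} if $w\beta(w')=w'\beta(w)$ for all $w,w'\in W$. The following is proved in Appendix \ref{appendix}.

\begin{lemma}\label{lem-sym}
Let $W\subset R_3$ be any subspace.
\begin{enumerate}
\item If $\operatorname{codim}W\leq8$, every symmetric map $W\to R_3$ is a scalar.
\item If $\operatorname{codim}W\leq1$, every symmetric map $W\to R_4$ is multiplication by a linear form.
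\item Multiplication by a nonzero element of $R_4$, respectively $R_1$, has rank at least $2$, respectively $3$, on $R_3$.
\end{enumerate}
\end{lemma}

\subsection{Hyperplane sections}
Put $\bar P=\CC[x_1,\dots,x_4]$. When the hyperplane $x_0=0$ is singled out, we write
\[F=F_4+x_0F_3+x_0^2F_2+x_0^3F_1+x_0^4F_0,\qquad F_i\in\bar P_i.\]

\begin{lemma}\label{lem-eleven}
Suppose $F_4$ is smooth, with Jacobian ring $\bar R$, and let $a\in\bar R_4$. The cubics $G\in\bar P_3$ such that $\lambda G=a$ in $\bar R_4$ for some $0\neq\lambda\in\bar P_1$ form a set of dimension at most $11$. Consequently, for every smooth hyperplane section of $X$, we have $\lambda F_3\neq0$ in $\bar R_4$ for all $\lambda\ne0$.
\end{lemma}

\begin{proof}
The ring $\bar R/\lambda$ is a quotient of a complete intersection of three ternary cubics, so its degree $4$ part has dimension at most $6$. As $\dim\bar R_3=16$ and $\dim\bar R_4=19$, the kernel of $\lambda\colon\bar R_3\to\bar R_4$ has dimension at most $3$. Adding $4$ parameters for $\lambda$ and $4$ for $I(F_4)_3$ gives $11$. For $a=0$ this is a condition of codimension at least $9$ on $F_3$, whereas hyperplanes depend on $4$ parameters.
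\end{proof}

Non-reduced plane quartics have codimension $7$, and planes in $\PP^4$ depend on $6$ parameters. So every plane section of $X$ is reduced. By Bertini's theorem, the general hyperplane through any given line cuts $X$ in a smooth surface.

\begin{lemma}\label{lem-lefschetz}
For every line $\ell\not\subset X$, a general pencil of hyperplanes containing $\ell$ is a Lefschetz pencil on $X$.
\end{lemma}

\begin{proof}
Fix $\ell=\{x=0\}$, in coordinates $(x,y)\in\CC^3\oplus\CC^2$. Consider smooth quartics $F$ with reduced plane sections, not containing $\ell$. Lines depend on $6$ parameters, so it suffices to show that the statement fails in codimension at least $7$.

The tangent hyperplane at $p$ contains $\ell$ exactly when $p$ lies on the curve
\[\Gamma=\{F=\partial_{y_1}F=\partial_{y_2}F=0\}.\]
This hyperplane defines a line in $\PP^2$ tangent to the projection $x(\Gamma)$. No component of $\Gamma$ projects to a point, since plane sections are reduced. None projects to a line, since the Gauss map is finite. So on each component the cubics $h_3(x)$ span at least $7$ dimensions, and the quartics $h_4(x)$ at least $9$.

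The statement holds if $\Gamma$ is generically reduced and the Gauss map is generically injective on it. Let $F$ be general in a component of the locus where one of these fails, and let $G$ be tangent to that component.

In the first case, along a component of $\Gamma$ there is a nontrivial relation $a\,dF+\sum b_i\,d(\partial_{y_i}F)=0$. Differentiating the equations of $\Gamma$ gives $aG+\sum b_i\partial_{y_i}G=0$ along it. Testing on $G=h_4$ if $a\not\equiv0$, and on $G=y_ih_3$ otherwise, shows that this imposes at least $7$ conditions.

In the second case there is a curve of pairs $p\neq q$ with $dF(p)=c\,dF(q)$. By biduality of plane curves we can scale so that $x(p)=x(q)$. Differentiating $F(p)=F(q)=0$ gives $G(p)=c\,G(q)$. Testing on $h_4$ if $c\not\equiv1$, and on $y_ih_3$ otherwise, again gives at least $7$ conditions.
\end{proof}

\subsection{The threefolds $X_\ell$}

\begin{proposition}\label{prop-jac}
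For every line $\ell\subset X$, the threefold $X_\ell$ is rationally connected and $H^3(X_\ell,\ZZ)$ has nonzero torsion. For general $\ell$, the model $X_\ell$ can be chosen with $H^3(X_\ell,\QQ)\cong V$.
\end{proposition}

\begin{proof}
The fibers of $f\colon\Bl_\ell X\to\PP^2$ are reduced plane cubics, so $f$ has sections \'etale locally. The Picard group is generated by two divisors of degree $3$ on the fibers. So $f$ has no rational section, and only finitely many fibers consist of a line and a smooth conic. By a dimension count, only finitely many planes meet $X$ in four lines. Thus $f$ has finitely many reducible fibers, and for general $\ell$ each has two components.

The Aronhold invariants, of degrees $8$ and $12$ on $\PP^2$, define a Weierstrass model $W\to\PP^2$ of the Jacobian \cite{ARVT}. \'Etale locally, $W$ arises from $\Bl_\ell X$ by contracting the finitely many fiber components which miss a section. Hence $W$ is terminal. Contracting its zero section gives a terminal Fano hypersurface of degree $12$ in $\PP(1,1,1,4,6)$, which is rationally connected. Take $X_\ell\to W$ to be a resolution which is an isomorphism over the smooth locus.

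The generic fiber of $f$ is a nontrivial torsor. It defines a nonzero Brauer class on the generic fiber of $W$, trivial on the zero section and trivial \'etale locally over $\PP^2$. Its residue along a divisor lying over a point is therefore zero. A divisor over a curve has geometrically integral generic fiber, so the residue along it comes from the curve. This residue vanishes by restriction to the zero section. Hence $\operatorname{Tors}H^3(X_\ell,\ZZ)=\operatorname{Br}(X_\ell)\neq0$.

The decomposition theorem identifies both $H^3(\Bl_\ell X)=V$ and $IH^3(W)$ with $IH^2(\PP^2,R^1f_*\QQ)$. For general $\ell$, each contracted curve is a single $(-2)$-curve on the preimage of a general line through its image. So the singularities of $W$ have type $cA_1$. They are resolved by blowing up points, with rational exceptional divisors, and then $H^3(X_\ell)=IH^3(W)$.
\end{proof}

\section{Conic bundles and del Pezzo fibrations}\label{sec-fibrations}

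In this section, $X$ is a very general quartic. We show that the minimal model program for a uniruled threefold with cohomology $V$ ends with a $\QQ$-Fano threefold.

\subsection{Prym varieties and the Burkhardt quartic}
By a \emph{Prym variety} we mean the anti-invariant part of the Jacobian of a smooth projective curve, possibly disconnected, under any involution. This includes products of Jacobians. Prym varieties of dimension $g$ form countably many families of dimension at most $3g$. Indeed, a connected double cover of a curve of genus $h$ with $2k$ branch points has $g=h-1+k$, and for $g>0$ it has $3h-3+2k$ moduli.

\begin{lemma}\label{lem-burkhardt}
There is a family of nodal quartic threefolds whose groups $IH^3$ define abelian sixfolds with at least $19$ moduli.
\end{lemma}

\begin{proof}
\textbf{Step 1: the vanishing cycles.} The Burkhardt quartic has $45$ nodes and defect $15$ (see \cite[Example 7.7]{CHNP}). So the relations among its vanishing cycles $\delta_p$ form a $15$-dimensional subspace of $\QQ^{45}$. The simple group $G\cong W(E_6)^+$ of order $25920$ permutes the nodes transitively, and acts on $\QQ^{45}$ by signed permutations.

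We use the following facts from \cite{ATLAS}. Subgroups of index $45$ are conjugate and have a unique nontrivial quadratic character. The permutation character is $1+20+24$. The irreducible characters of degree at most $15$ have degrees $1,5,5,6,10,10,15,15$, and those of degrees $5$ and $10$ are not real. It follows that $\QQ^{45}$ is induced from the nontrivial quadratic character, and that it is multiplicity free with at most three constituents. A rational subrepresentation of dimension $15$ is then irreducible. It is unique, since two of them would leave a third.

The same applies to the $45$ tritangent planes of a cubic surface. Write the $27$ weights of $E_6$ as $\pm\epsilon+e_i$ and $-e_i-e_j$, where $e_1+\dots+e_6=0$. A tritangent plane is a triple of weights with sum zero. Up to sign it defines a vector in the $15$-dimensional representation $\bigwedge^2\QQ^6$. Thirty of these vectors are
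\[t_{ij}=(\epsilon+e_i)\wedge(-\epsilon+e_j)=\epsilon\wedge(e_i+e_j)+e_i\wedge e_j\qquad(i\neq j).\]
By uniqueness, linear functionals on the span of the $\delta_p$ correspond to linear relations among the $45$ vectors. The value on $\delta_p$ is, up to sign, the coefficient of the corresponding vector.

\textbf{Step 2: a set of $21$ nodes.} Let $\Sigma$ consist of the $t_{ij}$ with $i\leq5$, except $t_{12},t_{23},t_{34},t_{41}$. Put $u_i=w_{i6}$. The relation $\sum_{i\le 5}w_{ij}t_{ij}=0$ means
\[w_{ij}-w_{ji}=u_i-u_j,\qquad\sum_{j\leq5,\,j\neq i}w_{ij}=2u_i\qquad(i,j\leq5).\]
The solutions supported on $\Sigma$ form a $6$-dimensional space, with coordinates $u_1,\dots,u_5$ and $z=w_{13}$. Among the $21$ coefficients are the five $u_i$, the four $w_{i+1,i}=u_{i+1}-u_i$ with $i\in\ZZ/4$, and the following ten, each of the form $\pm(z-v)$:
\[
\begin{array}{c|ccccc}
&w_{13}&w_{52}&w_{35}&w_{31}&w_{15}\\
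v&0&u_2&u_1+u_2&u_1-u_3&u_1+u_4\\ \hline
&w_{25}&w_{51}&w_{24}&w_{45}&w_{42}\\
v-u_5&0&u_4&u_1+u_2&u_1-u_3&u_1+u_4
\end{array}
\]
The five entries in each row are affinely independent. Consider a linear relation among the squares of these $19$ forms. The coefficients of $zu_5$ and $u_iu_5$, for $i\le4$, show that the second row does not occur. The coefficients of $z^2$ and $zu_i$ then exclude the first row. The remaining nine squares are clearly independent. So all $19$ squares are independent.

\textbf{Step 3: periods.} The nodes can be smoothed independently \cite{Na}. Keep the $24$ nodes outside $\Sigma$, and smooth those in $\Sigma$ with parameters $t_p$. The remaining nodes have vanishing cycles of rank $30-6$, so $IH^3$ has rank $12$. By the Picard--Lefschetz formula, its period matrix is
\[\frac1{2\pi i}\sum_{p\in\Sigma}\log(t_p)\,w_p^2+(\text{holomorphic}),\]
where the $w_p$ are the linear forms of Step 2. Its derivatives along $t_p\partial/\partial t_p$ span at least $19$ dimensions near the origin.
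\end{proof}

\begin{proposition}\label{prop-prym}
$J(X)$ is not isogenous to a Prym variety.
\end{proposition}

\begin{proof}
Otherwise, by countability, the isogeny exists in a family dominating the space of quartics. Specialize along a curve to a nodal quartic, and apply stable reduction to the curves with involution. Comparing the middle weight parts of the limits shows that $IH^3$ of every nodal quartic defines an abelian variety isogenous to a Prym variety. This contradicts Lemma \ref{lem-burkhardt}, because $19>3\cdot6$.
\end{proof}

\subsection{Local systems of small rank}

\begin{proposition}\label{prop-dp}
Let $\LL$ be a $\QQ$-local system of rank at most $8$ with finite monodromy, on an open subset $j\colon C^\circ\hookrightarrow\PP^1$. Then $V\not\cong H^1(\PP^1,j_*\LL)(-1)$.
\end{proposition}

\begin{proof}
Otherwise this holds in a family dominating the moduli of quartics, and the two polarizations are proportional by irreducibility of the monodromy. Let $\rho\colon C\to\PP^1$ be the Galois cover trivializing $\LL$, with group $G$ acting on the fiber $\Lambda$. Then
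\[R_3=H^0\bigl(\PP^1,(\rho_*\omega_C\otimes\Lambda)^G\bigr)\]
is the space of sections of a vector bundle of rank at most $8$. Let $W$ be the subspace of sections vanishing at $\infty$, which has codimension at most $8$. Multiplication by the affine coordinate $t$ is a non-scalar map $W\to R_3$.

The codifferential of the period map factors through the product $R_3\times R_3\to H^0(C,\omega_C^2)$ defined by an invariant form on $\Lambda$. This product takes the same value on $(tw,w')$ and $(w,tw')$. So multiplication by $t$ is symmetric, contradicting Lemma \ref{lem-sym}(1).
\end{proof}

\subsection{The minimal model program}

\begin{proposition}\label{prop-mmp}
Let $Y$ be a smooth projective uniruled threefold with $H^3(Y)\cong V$. Then $Y$ is birational to an irrational $\QQ$-Fano threefold $Y'$ with $IH^3(Y')\cong V$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop-prym}, $J(Y)$ is not isogenous to a product of Jacobians. In particular $Y$ is irrational \cite{CG}. Let $Y'\to Z$ be the Mori fiber space produced by a minimal model program. There is a common open subset $U$ whose complement in $Y'$ has dimension at most one. The group $H^4_c(U)=H^4(Y')$ is pure of weight $4$, as $Y'$ has isolated singularities. The exact sequence of $U\subset Y$ therefore gives
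\[V\cong IH^3(Y')\oplus\bigoplus_iH^3(E_i),\]
where the $E_i$ are resolutions of the contracted divisors. These are birationally ruled, so each $H^3(E_i)$ is the Hodge structure of a Jacobian. As $V$ is simple, $V\cong IH^3(Y')$.

Suppose $Z$ is a surface, with resolution $\tilde Z$. After removing finitely many fibers, $Y'\to Z$ is a conic bundle with smooth discriminant. The decomposition theorem writes $IH^3(Y')$ as the sum of $H^3(\tilde Z)$, $H^1(\tilde Z)(-1)$ and the Hodge structure of the Prym variety of the discriminant cover. The first two are isomorphic, so they vanish by simplicity. This contradicts Proposition \ref{prop-prym}.

Suppose $Z$ is a curve. The fibers are irreducible and birationally ruled. The decomposition theorem writes $IH^3(Y')$ as the sum of $H^1(Z)(-1)$, the groups $H^3$ of resolutions of the reduced singular fibers, and $H^1(Z,j_*\LL)(-1)$. Here $\LL$ is the local system of root lattices of the smooth fibers, of rank at most $8$. All summands but the last come from Jacobians, so they vanish. Then $Z=\PP^1$, contradicting Proposition \ref{prop-dp}. Hence $Z$ is a point.
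\end{proof}

\section{Moduli of $\QQ$-Fano threefolds}\label{sec-moduli}

In this section, $Y$ is an irrational $\QQ$-Fano threefold. We bound its equisingular deformations and then study $|-K_Y|$.

\subsection{The moduli inequality}
Let $\cY\to Y$ be the stack of local index one covers, so that $L=\omega_{\cY}^{-1}$ is a line bundle. The stack $\cY$ has isolated hypersurface singularities. Let $U$ be its smooth locus. We have $H^0(U,T_U)=0$, since otherwise $Y$ would be birationally ruled and hence rational. Let $\pi\colon\tilde\cY\to\cY$ be a log resolution, an isomorphism over $U$, with exceptional divisor $E$. Put
\[\cK=R\pi_*\Omega^2_{\tilde\cY}(\log E)(-E),\qquad\TT=R\mathcal Hom(\Omega^1_\cY,\oh_\cY).\]
Then $H^q(\cK)=\gr_F^2H^{q+2}_c(U)$. The singularities are rational and the class group has rank one. So, with $\dim IH^3(Y)=2g$,
\begin{equation}\label{eq-chiK}
H^1(\cK)=IH^{2,1}(Y),\qquad\chi(\cK)=1-g.
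\end{equation}
The discrepancies are nonnegative, so $T_{\tilde\cY}(-\log E)\subset\Omega^2_{\tilde\cY}(\log E)(-E)\otimes\pi^*L$. Hence a family with a simultaneous log resolution has a Kodaira--Spencer map $\kappa$ with values in $H^1(\cK\otimes L)$.

We write the basket of $Y$ as $\{\frac1r(1,-1,b)\}$, and refer to \cite{Re} for baskets and the classification of terminal singularities.

\begin{theorem}\label{thm-moduli}
We have $h^1(\cK\otimes L)\leq g+20-h^0(L)-\sum(r-1)$, where the sum is over the basket.
\end{theorem}

The proof needs a local estimate. At a singular point $p$ of $\cY$, both $\cK$ and $\TT\otimes\omega_\cY$ have cohomology in degrees $0$ and $1$ only. They agree in degree $0$, and in degree $1$ the first injects into the second \cite[\S1 and Theorem 2.1]{FL}. Let $Q_p$ be the cokernel, a quotient of $T^1_p\otimes\omega_\cY$. If $p$ has index $r$, put $q_k(p)=\dim(Q_p\otimes L^k)^{\mu_r}$. Then
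\begin{equation}\label{eq-local}
\chi(\cK\otimes L^k)=\chi(\TT\otimes L^{k-1})+\sum_pq_k(p).
\end{equation}

\begin{lemma}\label{lem-local}
We have $q_0(p)\leq q_1(p)$.
\end{lemma}

\begin{proof}
Assume $r>1$, and let $f(x,y,z,w)=0$ be the index one cover. Up to a character, $Q_p$ is a quotient ring $A$ of the Tjurina algebra. Let $a_i$ be the dimension of the part of $A$ of weight $i\in\ZZ/r$. Then $q_1=a_{\operatorname{wt}f}$ and $q_0=a_{\operatorname{wt}f-\operatorname{wt}\omega}$.

For type $cA/r$, the equation is $xy+h(z^r,w)$ with weights $(a,-a,1,0)$. The ring $A$ is a quotient of $\CC[z,w]$, and multiplication by $z^{r-1}$ maps weight $0$ onto weight $-1$. So $q_0=a_{-1}\leq a_0=q_1$.

In all other cases $r\le4$. For a generator $\zeta\in\mu_r$ we claim that
\begin{equation}\label{eq-trace}
\operatorname{Re}\tr(\zeta\mid Q_p)\leq0.
\end{equation}
Let $M$ be the Milnor fiber of the equivariant smoothing $f+t$, or $f+tw$ for type $cAx/4$. By finite determinacy and Bertini's theorem, this is induced by an equivariant smoothing of a hypersurface in $\PP^4$ with a single singular point: add general semi-invariant terms of high order, up to a degree congruent to $\operatorname{wt}f$. Apply the equivariant form of \eqref{eq-local} to this hypersurface. The Euler characteristic of $\TT\otimes\omega$ is constant in the smoothing, so the vanishing cycle sequence gives $Q_p\cong\gr^2_FH^3(M)$ as representations.

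Let $\Lk$ be the link. By \cite{St1}, $H^3(M)$ has only the Hodge pieces $\gr^1_F$ and $\gr^2_F$. It surjects onto $H^3(\Lk)$, which has type $(2,2)$, and the two Hodge pieces of the kernel are dual. Therefore
\[2\operatorname{Re}\tr(\zeta\mid Q_p)=\tr(\zeta\mid H^3(M))+\tr(\zeta\mid H^2(\Lk)).\]
The first trace is $1-k$, where $k$ is the number of fixed points of $\zeta$ on $M$. This is the number of points of index $r$ in the basket of $p$.

The group $H^2(\Lk)$ is the rational class group of the cover. Take a small analytic $\QQ$-factorialization of $(Y,p)$ \cite{Ka}, pull it back to the cover, and let $\Gamma$ be the exceptional tree of rational curves. Then $H^2(\Gamma)\subset H^2(\Lk)$ contains all invariants. Nontrivial characters of $\mu_r$ have nonpositive real part at $\zeta$, so
\[\tr(\zeta\mid H^2(\Lk))\leq\tr(\zeta\mid H^2(\Gamma))=\#\Gamma^\zeta-1.\]
Each fixed point gives a point of index $r$ on the $\QQ$-factorialization. A small modification preserves $k$, which is a fixed nonzero multiple of the local holomorphic Lefschetz number of $\zeta$. Hence $\#\Gamma^\zeta\leq k$, proving \eqref{eq-trace}.

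For $r=2$, inequality \eqref{eq-trace} is the lemma. For type $cAx/4$, the equation is $x^2+y^2+h(z,w)$ with weights $(1,3,1,2)$, and $(q_0,q_1)=(a_1,a_2)$. Here \eqref{eq-trace} gives $a_1\leq a_3$, and multiplication by $z$ gives $a_3\leq a_2$.

For type $cD/3$, the weights are $(1,2,2,0)$ and $(q_0,q_1)=(a_1,a_0)$. Here \eqref{eq-trace} gives $2a_1\leq a_0+a_2$. For a general coordinate $z$ of weight $2$, the section $z=0$ is the $D_4$ singularity $w^2+x^3+y^3+\cdots$. So $A/z$ is spanned by $1,x,y,xy$, and $a_2\leq a_0+1$. Thus $a_1\leq a_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-moduli}]
Steenbrink's theorem \cite{St2} says that $\Omega^p(\log E)(-E)$, twisted by the pullback of an ample line bundle, has no cohomology in degrees $q>3-p$. Apply it to a cyclic cover of $\cY$ branched along a general pluri-anticanonical divisor, which is a projective variety, and take invariants. We get $H^q(\cK\otimes L)=0$ for $q\geq2$. Also $H^0(\cK\otimes L)=H^0(U,T_U)=0$. By \eqref{eq-chiK}, \eqref{eq-local} and Lemma \ref{lem-local},
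\[h^1(\cK\otimes L)+1-g\leq-\chi\bigl(\TT\otimes(\oh-L^{-1})\bigr).\]

Apply Riemann--Roch on $\cY$ to $\xi=(\TT-L-2\oh)\otimes(\oh-L^{-1})$. The main term is $-c_1c_2=-24+\sum(r-\frac1r)$. As in \cite[\S\S9--10]{Re}, the local terms are unchanged by $\QQ$-smoothing and can be computed on the basket. A point $\frac1r(1,-1,b)$ contributes
\[\frac1r\sum_{\zeta\neq1}\frac{(\zeta+\zeta^{-1}-2)(1-\zeta^{-b})}{(1-\zeta)(1-\zeta^{-1})(1-\zeta^{-b})}=-\frac{r-1}r.\]
So $\chi(\xi)=-24+\sum(r-1)$. Since $\chi((L+2\oh)\otimes(\oh-L^{-1}))=h^0(L)+3$, the theorem follows.
\end{proof}

\subsection{Anticanonical divisors}
For the rest of this section assume that $g=30$ and $h^1(\cK\otimes L)=45+c$ with $c\geq0$.

\begin{corollary}\label{cor-table}
The invariants of $Y$ appear in the following table.
\[
\begin{array}{c|cccccc}
\text{type}&\mathrm I&\mathrm{II}&\mathrm{III}&\mathrm{IV}&\mathrm V&\mathrm{VI}\\ \hline
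\text{indices in the basket}&\varnothing&\varnothing&2&2&2,2&3\\
h^0(L)&5&4&3&4&3&3\\
L^3&4&2&1/2&5/2&1&2/3\\
c&0&\leq1&\leq1&0&0&0
\end{array}
\]
\end{corollary}

\begin{proof}
Theorem \ref{thm-moduli} gives $c+h^0(L)+\sum(r-1)\leq5$. Reid's formula gives
\[0<L^3=2h^0(L)-6+\sum\frac{b(r-b)}r\leq2h^0(L)-6+\frac12\sum(r-1).\]
Hence $h^0(L)\geq3$, and the table lists what remains.
\end{proof}

\begin{lemma}\label{lem-elephant}
For general $S\in|L|$, the pair $(Y,S)$ is log canonical. In types $\mathrm I$ and $\mathrm{II}$, the system $|L|$ is base point free. In type $\mathrm{III}$, its base scheme on $\cY$ is the reduced point $o$ of index two. Blowing up $o$ gives an elliptic fibration over $\PP^2$ with a section, whose restriction to a general line is a K3 surface.
\end{lemma}

\begin{proof}
A terminal Gorenstein Fano threefold of Picard number one whose anticanonical system has base points is not $\QQ$-factorial \cite{JR}, \cite[Proposition 4.1]{KP}. This settles types I and II.

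In the other types let $r$ be the index of $Y$. If $L\equiv qA$ for a Weil divisor $A$, then $q^3$ divides $rL^3\in\{1,2,5\}$. So $L$ is primitive and all members of $|L|$ are integral. In particular $|L|$ is not composed with a pencil, and for general $S,S'$ the cycle $S\cdot S'$ has a moving part. Curves have degree in $\frac1r\ZZ$, and in $\ZZ$ if they avoid the non-Gorenstein points.

In type III, $S\cap S'$ is therefore an integral curve not in the base locus. The base scheme has degree $1/2$ and contains $o$, so it equals $o$. The remaining assertions follow from Bertini's theorem and adjunction.

In types IV--VI, let $\fb$ be the base ideal on $\cY$. By Nadel vanishing,
\begin{equation}\label{eq-nadel}
H^0(L)\to H^0\bigl(L\otimes\oh/\cJ(\fb^t)\bigr)\quad\text{is surjective for }t<2.
\end{equation}
Suppose $(Y,S)$ is not log canonical. Then some divisorial valuation $v$, with log discrepancy $A(v)$, satisfies $v(\fb)>A(v)$.

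We claim that every base curve has multiplicity one in $S\cdot S'$. In types V and VI this follows from $rL^3=2$. In type IV the multiplicity is at most $4$, so the pair is log canonical at the generic points of curves \cite{dFEM}. Then $\cJ(\fb^{1-\varepsilon})$ has finite cosupport, which by \eqref{eq-nadel} contains no Gorenstein point. Thus $v$ is centered at the point of index two. The sections of $L$ are odd functions there, so they all vanish to order at least $3$. Consequently every curve of degree $1/2$ is a base curve. As $Y$ is irrational, the map $Y\dashrightarrow\PP^3$ has degree at least $2$, or its image is a surface of degree at least $2$. Either way the moving part of $S\cdot S'$ has degree at least $2$, which proves the claim.

By the claim, $\cJ(\fb^{2-\varepsilon})$ has finite cosupport. Its elements have valuation greater than $(2-\varepsilon)v(\fb)-A(v)>A(v)$. By \eqref{eq-nadel}, every local section of $-K_Y$ at the center of $v$ then has valuation greater than $A(v)$. This is impossible, because the general local anticanonical divisor at a terminal point is empty or Du Val \cite[(6.4)]{Re}, and so gives a log canonical pair.
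\end{proof}

\section{Anticanonical divisors and hyperplane sections}\label{sec-compare}

In this section, $B$ is a smooth variety with a family of quartics $X_b=\{F_b=0\}$, \'etale over their moduli space. We are given a family of irrational $\QQ$-Fano threefolds $Y_b$ with a simultaneous log resolution, and an isomorphism of variations of Hodge structure $IH^3(Y_b)\cong V_b$. Our goal is the following.

\begin{theorem}\label{thm-family}
For very general $b$, either $Y_b\cong X_b$, or $Y_b$ is birational to $(X_b)_\ell$ for a line $\ell\subset X_b$.
\end{theorem}

We usually drop the subscript $b$. The map $\kappa\colon T_bB=R_4\to H^1(\cK\otimes L)$ is injective for general $b$. Indeed, a vector field in its kernel would lift to the family of threefolds, and periods would be constant along it. So Corollary \ref{cor-table} applies, and the image of $\kappa$ has codimension $c\leq1$.

\subsection{Periods of anticanonical forms}
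Let $N\to B$ be the space of pairs $(b,s)$ with $0\neq s\in H^0(L)$. Let $S$ be the divisor of $s$, and let $\Omega=1/s$, a $3$-form on $U\setminus S$. Its class is a section of the local system $H^3(U\setminus S)$ over a dense open subset of $N$. We identify $V=W_3H^3(U)$ and $R_3=V^{2,1}=H^1(\cK)$.

\begin{lemma}\label{lem-inject}
For very general $b$ and every $s\neq0$, the map $V\to H^3(U\setminus S)$ is injective.
\end{lemma}

\begin{proof}
Its kernel is the sum of the images of the Gysin maps $H^1(S_i)(-1)\to V$, where the $S_i$ are resolutions of the components of $S$. Each Gysin map is injective. Indeed, a holomorphic $1$-form in its kernel is the residue of a logarithmic $2$-form, and $H^0(U,\Omega^2_U(S))=H^0(U,T_U)=0$. So if the lemma fails, then $V\cong H^1(S_i)(-1)$ for some $i$. By adjunction $S_i$ has Kodaira dimension at most $0$. Having irregularity $30$, it is birationally ruled. This contradicts Proposition \ref{prop-prym}.
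\end{proof}

\begin{lemma}\label{lem-derivative}
Let $\alpha\in H^1(\cK)$ and $v\in T_bB$ satisfy $s\alpha=\kappa(v)$. With a suitable sign convention for $\kappa$, at a general point of $N$ the vector $v$ has a lift $\tilde v$ with $\nabla_{\tilde v}\Omega=\alpha$. Moreover, for very general $b$ and every $s\ne0$, the kernel of $s\colon H^1(\cK)\to H^1(\cK\otimes L)$ has dimension at most $5$.
\end{lemma}

\begin{proof}
Represent $\alpha\in F^2V$ on $U$ by a \v Cech--de Rham cocycle, consisting of $2$-forms $\alpha_{ij}$ and $3$-forms $\eta_i$ with $d\alpha_{ij}=\eta_j-\eta_i$. The vector fields $\theta_{ij}=s\alpha_{ij}$ define the first order deformation $v$. The Lie derivative of $\Omega$ along $\theta_{ij}$ is $d\alpha_{ij}$. So the forms $\Omega+\varepsilon\eta_i$ glue on this deformation, and their Gauss--Manin derivative is $\alpha$. Their inverses $s-\varepsilon s^2\eta_i$ are regular. They define a deformation of $s$, which is the lift $\tilde v$.

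For $v=0$ and any $s\neq0$, the same computation shows that $\alpha$ equals the class of $s'/s^2$ in $H^3(U\setminus S)$, for some $s'\in H^0(L)$. Now use Lemma \ref{lem-inject}.
\end{proof}

On a dense open subset of $N$, define a distribution by
\[\cD=\{\tilde v\in TN:\nabla_{\tilde v}\Omega\in V_\CC\},\qquad\alpha(\tilde v)=\nabla_{\tilde v}\Omega\quad\text{for }\tilde v\in\cD.\]
It is integrable, since its leaves are the level sets of $\Omega$ modulo $V$. By Lemma \ref{lem-elephant}, $\Omega$ has logarithmic poles, so its class lies in $F^3$. By Griffiths transversality $\alpha$ takes values in $R_3$. Since $\nabla$ is flat, $\alpha$ is closed on each leaf. Reducing this identity modulo $F^2$ gives
\begin{equation}\label{eq-cubic}
u\cdot\alpha(\tilde v)=v\cdot\alpha(\tilde u)\in R_7\qquad(\tilde u,\tilde v\in\cD),
\end{equation}
where $u,v\in R_4$ are the images of $\tilde u,\tilde v$.

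\begin{proposition}\label{prop-linear}
The subspace $\alpha(\cD)\subset R_3$ has codimension at most $c$. There is an injective linear map $x\colon H^0(L)\to P_1$, depending algebraically on $b$, such that
\[v=x(s)\,\alpha(\tilde v)\qquad\text{for all }\tilde v\in\cD.\]
\end{proposition}

\begin{proof}
Let $W_s=\{\alpha\in R_3:s\alpha\in\kappa(R_4)\}$, which has codimension at most $c$. By Lemma \ref{lem-derivative}, $W_s\subset\alpha(\cD)$. By \eqref{eq-cubic}, the map $\kappa^{-1}\circ s\colon W_s\to R_4$ is symmetric. So it is multiplication by a linear form $x(s)$, by Lemma \ref{lem-sym}(2). For any $\tilde v\in\cD$, equation \eqref{eq-cubic} gives $(v-x(s)\alpha(\tilde v))W_s=0$. Lemma \ref{lem-sym}(3) yields the displayed formula.

For general $s,s'$, the form $x(s+s')-x(s)-x(s')$ annihilates $W_s\cap W_{s'}$, so it vanishes by Lemma \ref{lem-sym}(3). Thus $x$ extends to a linear map. Any $s_0$ is a sum $s+s'$ of two sections in a given dense open set. If $x(s_0)=0$, then $s_0$ kills $W_s\cap W_{s'}$, which has dimension at least $28$. By Lemma \ref{lem-derivative}, $s_0=0$.
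\end{proof}

\subsection{The leaves}
To $(b,s)\in N$ we can now attach the hyperplane section $S_X=X\cap\{x(s)=0\}$. It is smooth in general, because $h^0(L)\geq3$. We also attach the $3$-form
\[\Omega_X=\Res_X\frac{\mathrm{vol}}{x(s)F}\quad\text{on }X\setminus S_X.\]
Normalize the identification $R_3=V^{2,1}$ as $\alpha\mapsto-\Res(\alpha\,\mathrm{vol}/F^2)$. Then deforming $F$ by $x(s)\alpha$ changes the class of $\Omega_X$ by $\alpha$.

\begin{lemma}\label{lem-leaves}
Along a general leaf of $\cD$, the surface $S_X$ is constant up to projective equivalence, and $\nabla\Omega_X=\alpha=\nabla\Omega$. The map $\alpha\colon\cD\to R_3$ is injective.
\end{lemma}

\begin{proof}
Consider the quartics $F_b$, for $(b,s)$ in the leaf, written in all coordinate systems in which the hyperplane $x(s)=0$ is $x_0=0$. Locally they form a manifold $\hat Z\subset P_4$. Let $\fp\subset\mathfrak{gl}_5$ be the stabilizer of this hyperplane, which has codimension $4$. By Proposition \ref{prop-linear},
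\[\fp F\subset T_F\hat Z\subset x_0P_3+I(F)_4,\]
and the second inclusion has codimension at most $4+c\leq5$. So along a general fiber of the map $F\mapsto F_4$ on $\hat Z$, the cubic $F_3$ ranges over a set of dimension at least $15$.

The tangent space to the image of this map contains $I(F_4)_4$. It is contained in $I(F_4)_4+\bar P_1F_3$ for each such $F_3$. By Lemma \ref{lem-eleven} it equals $I(F_4)_4$. Thus $S_X$ is constant.

Up to a change of coordinates, a vector $\tilde v\in\cD$ moves $F$ by $x_0\alpha(\tilde v)$ and moves the linear form by $\eta x_0+\lambda$, with $\eta\in\CC$ and $\lambda\in\bar P_1$. This moves $S_X$ by $-\lambda F_3$, so $\lambda=0$ by Lemma \ref{lem-eleven}. Hence on the leaf $\nabla\Omega_X-\alpha$ is the product of $\Omega_X$ and a scalar $1$-form. Taking residues on $S_X$ shows that this $1$-form is closed, say $d\log f$. Then $\nabla(\Omega_X/f)=\alpha/f$. Both $\alpha$ and $\alpha/f$ are closed, so $df\wedge\alpha=0$. As $\alpha$ has rank at least $2$, we get $df=0$.

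Finally, suppose $\alpha(\tilde v)=0$. Then $v=0$, and by what we have just shown $\tilde v$ does not move $x(s)$. Since $x$ is injective, $\tilde v=0$.
\end{proof}

\begin{lemma}\label{lem-full}
If $\alpha(\cD)=R_3$, then $h^0(L)=5$.
\end{lemma}

\begin{proof}
Suppose $\delta=h^0(L)-1\in\{2,3\}$. Let $\hat N\subset P_4$ be the union of the manifolds $\hat Z$ above. It has codimension $4-\delta$. By the previous proof, $T_F\hat Z=x_0P_3+\fp F$. So $\hat N$ is dense in $D\times x_0P_3$, for a $\mathrm{GL}_4$-invariant subvariety $D\subset\bar P_4$ of codimension $4-\delta$.

Fix a general $F_4\in D$. For general $F_3,\dots,F_0$, write $x(H^0(L))=\CC x_0\oplus\Lambda$ with $\Lambda\subset\bar P_1$. Then
\[F_4+\lambda F_3+\lambda^2F_2+\lambda^3F_1+\lambda^4F_0\in D\qquad\text{for all }\lambda\in\Lambda.\]
Since $B$ dominates the moduli of quartics, $TD+\bar P_1F_3=\bar P_4$. So $\Lambda=\{\lambda:\lambda F_3\in TD\}$, which does not depend on $F_2$. Expand a local equation of $D$ to second order in $\lambda$, and vary $F_2$. We find that every conormal vector $\varphi$ of $D$ satisfies
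\[\varphi(\Lambda^2\bar P_2)=0.\]
Also $\varphi(I(F_4)_4)=0$. As $F_4$ is smooth, $I(F_4)_4$ surjects onto the $1$-jets at each point. So a nonzero $\varphi$ cannot annihilate $\Lambda'^2\bar P_2$ for any $3$-dimensional $\Lambda'\subset\bar P_1$. This excludes $\delta=3$.

Let $\delta=2$. The quartic form $\lambda\mapsto\varphi(\lambda^4)$ has multiplicity at least $3$ along the line $\PP(\Lambda)$. If this line moved with $F_3$, the form would have a triple plane, which we have just excluded. So $\Lambda$ is constant, and $TD\supset\Lambda\bar P_3+I(F_4)_4$. The quotient of $\bar P_4$ by this subspace is the space of binary quartics modulo a base point free system of cubics. It has dimension at most $1$, whereas $D$ has codimension $2$.
\end{proof}

\subsection{Comparing the K3 surfaces}
Assume that $Y$ has type II or III. By Lemma \ref{lem-elephant}, a general $S$ is a K3 surface with at most one node, and it avoids the singular points of $\cY$. Let $\omega$ and $\omega_X$ be the residues of $\Omega$ on $S$ and of $\Omega_X$ on $S_X$. Let $\mathsf T$ and $\mathsf T_X$ be the local systems of transcendental cohomology of the very general surfaces $S$ and $S_X$.

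\begin{proposition}\label{prop-k3}
The local systems $\mathsf T$ and $\mathsf T_X$ are isomorphic over a dense open subset of $N$.
\end{proposition}

\begin{proof}
By local Torelli for K3 surfaces, the leaves of $\cD$ are the loci where $(S,\omega)$ is constant, so they are algebraic. Let $Z$ be a very general leaf, replaced by an \'etale cover of an open subset on which $S$ and $S_X$ form constant families. The residue sequences give admissible variations of mixed Hodge structure
\[0\to V\to\mathsf H\to\mathsf T(-1)\to0,\qquad0\to V\to\mathsf H_X\to\mathsf T_X(-1)\to0\]
on $Z$, in which $F^3$ is spanned by $\Omega$ and by $\Omega_X$. Let $e\colon\mathsf T\to H^1(Z,V)$ and $e_X\colon\mathsf T_X\to H^1(Z,V)$ be the connecting maps. By Lemma \ref{lem-leaves},
\[e(\omega)=[\alpha]=e_X(\omega_X).\]

By the theorem of the fixed part \cite{SZ}, $H^0(Z,\mathsf H)$ is a mixed Hodge substructure of every fiber. Its image $\ker e$ is then a Hodge substructure of the simple Hodge structure $\mathsf T$. If it were all of $\mathsf T$, then $\omega$ would lift to a flat section of $F^3\mathsf H$. This section would be $\Omega$, forcing $\alpha=0$. So $e$ is injective, and likewise $e_X$.

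Both images equal the smallest rational subspace whose complexification contains $[\alpha]$. Hence at a very general point of $N$ there is a rational isomorphism $\mathsf T\to\mathsf T_X$ taking $\omega$ to $\omega_X$, and it is unique. By countability, one flat isomorphism has this property on an analytic open set. By analytic continuation and uniqueness, it commutes with monodromy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-family}]
In type I, the base point free system $|L|$ presents $Y$ as a quartic or as a double cover of a quadric. Since $Y$ has $45$ moduli, it is a smooth quartic. A smooth quartic whose intermediate Jacobian is isogenous to that of a very general one is isomorphic to it \cite{Do}, \cite[\S4]{Vo}. So $Y\cong X$.

Otherwise Lemma \ref{lem-full} and Proposition \ref{prop-linear} give $c=1$. So $Y$ has type II or III, and by Lemma \ref{lem-leaves} the leaves have dimension $29$.

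\textbf{Type II.} The hyperplanes $x(s)=0$ are those through a point of $\PP^4$. By Lemma \ref{lem-lefschetz}, a general pencil of them is a Lefschetz pencil, with $4\cdot3^3=108$ singular members. On it $\mathsf T_X$ is the primitive cohomology, irreducible of rank $21$. Hence $H^1(\PP^1,j_*\mathsf T_X)$ has dimension $108-42=66$. On the other hand, the base curve $C$ of the corresponding pencil on $Y$ is smooth of genus $2$. So $H^1(\PP^1,j_*\mathsf T)$ is a summand of $IH^3(\Bl_CY)$, which has dimension $64$. This contradicts Proposition \ref{prop-k3}.

\textbf{Type III.} The hyperplanes $x(s)=0$ are those through a line $\ell$. The surfaces $S$ are elliptic, so $\mathsf T$ has rank at most $20$. By Lemma \ref{lem-lefschetz} and Proposition \ref{prop-k3}, we must have $\ell\subset X$. Now $x$ identifies the base $\PP^2$ of the elliptic fibration of $Y$ with the base of $\Bl_\ell X\to\PP^2$. Let $\LL$ and $\LL_X$ be the local systems $H^1$ of the smooth fibers of these two fibrations.

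As $\dim N=48$, the pairs $(S,\omega)$ have $48-29=19$ moduli. So $S$ has $18$ moduli, and its resolution is a general elliptic K3 surface with a section. In particular the monodromy group of $\LL$ is $\mathrm{SL}_2(\ZZ)$, and $\mathsf T$ is the local system on the dual plane whose fiber at a line $m$ is $H^1(m,j_*\LL|_m)$. Similarly $\mathsf T_X$ is a summand of the local system with fibers $H^1(m,j_*\LL_X|_m)$.

These local systems are the generic parts of the Radon transforms of $IC(\LL)$ and $IC(\LL_X)$. The Radon transform is an equivalence between perverse sheaves on dual projective spaces, modulo constant sheaves \cite{Br}. So Proposition \ref{prop-k3} shows that the simple object $IC(\LL)$ is a constituent of $IC(\LL_X)$. Thus $\LL\cong\LL_X$.

The generic fiber of $Y$ is therefore isogenous to the Jacobian of the generic fiber of $\Bl_\ell X$ \cite[\S4.4]{De}. Its monodromy group is $\mathrm{SL}_2(\ZZ)$, so it has no nontrivial cyclic isogeny. The two elliptic curves are thus isomorphic, and $Y$ is birational to $X_\ell$.
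\end{proof}

\section{Birational and categorical Torelli theorems}\label{sec-torelli}

In this section, we deduce the results stated in the introduction.

\subsection{Hodge-theoretic Torelli theorems}

\begin{proof}[Proof of Theorems \ref{thm-integral} and \ref{thm-rational}]
Consider triples consisting of a smooth quartic $X$, a smooth projective uniruled threefold $Y$ and an isogeny $J(Y)\to J(X)$. They are parametrized by countably many varieties. Fix a countable algebraically closed field $k\subset\CC$ over which these varieties and their families of threefolds are defined. Take $X$ very general in the sense of Section \ref{sec-fibrations}, with coefficients algebraically independent over $k$.

A given triple is then a generic point of a family over $k$ which dominates the space of quartics. The $\QQ$-Fano model given by Proposition \ref{prop-mmp} spreads out, together with a resolution. Apply Theorem \ref{thm-family} to a very general slice of the base which is generically finite over the moduli space. It shows that at some point which is generic over $k$, the threefold $Y$ is birational to $X$ or to some $X_\ell$. This conclusion is invariant under $\operatorname{Aut}(\CC/k)$, so it holds for the given triple.

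The torsion of $H^3(Y,\ZZ)$ is a birational invariant. It vanishes for $X$, and not for $X_\ell$, by Proposition \ref{prop-jac}. The same proposition shows that the second case occurs. This proves Theorem \ref{thm-rational}, which contains Theorem \ref{thm-integral}.
\end{proof}

\subsection{Kuznetsov components and cancellation}

\begin{proof}[Proof of Theorem \ref{thm-categorical}]
Topological K-theory, with its Hodge structure, is additive in semiorthogonal decompositions and invariant under Fourier--Mukai equivalences \cite{Bl,Pe}. Exceptional objects contribute nothing in odd degree. So $K_1^{\mathrm{top}}(Y)\cong K_1^{\mathrm{top}}(X)$, and this group is torsion free. Rationally it is the sum of Tate twists of $H^1(Y)$, $H^3(Y)$ and $H^5(Y)$. As $V$ is simple, $H^1(Y)=0$ and $H^3(Y)\cong V$.

By Theorem \ref{thm-rational} and Proposition \ref{prop-jac}, $Y$ is rationally connected, hence simply connected. The Atiyah--Hirzebruch spectral sequence then gives $K_1^{\mathrm{top}}(Y)=H^3(Y,\ZZ)$. So we are in case (1) of Theorem \ref{thm-rational}.
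\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-stable}]
Rational connectedness and the torsion of $H^3(Y,\ZZ)$ are stable birational invariants. So $Y$ is rationally connected and $H^3(Y,\ZZ)$ is torsion free. By \cite[\S3]{Vo}, stable birationality to a very general quartic gives a nonzero homomorphism $J(X)\to J(Y)$. It is an isogeny, because $J(X)$ is simple and $b_3(Y)=60$. Now apply Theorem \ref{thm-rational}.
\end{proof}

\appendix
\section{A symmetrizer lemma for subspaces}\label{appendix}

In this appendix we prove Lemma \ref{lem-sym}. We work in the Jacobian ring $\CC[x_0,\dots,x_4]/(x_0^3,\dots,x_4^3)$ of the Fermat quartic. In degree $3$ it has ten squarefree monomials, and twenty monomials $x^2y$. We call $x$ the \emph{root} of $x^2y$. Each variable divides $14$ of these $30$ monomials.

\begin{lemma}\label{lem-monomial}
If $A$ and $B$ are nonempty sets of cubic monomials with $A\cdot B=0$, then $|A|+|B|\leq21$.
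\end{lemma}

\begin{proof}
Two squarefree monomials have nonzero product, so we may assume that $B$ contains none. The monomial $x^2y$ is killed by $17$ cubic monomials: those divisible by $x$, and the three $y^2z$ with $z\neq x$. If all elements of $B$ have the same root, then $|A|+|B|\leq17+4$.

Otherwise $A$ contains at most $3$ squarefree monomials. From the description above, two monomials with different roots are both killed by at most $8$ non-squarefree monomials. Any cubic monomial is killed by at most $12$ non-squarefree ones. If $A$ has elements with different roots, then $|A|+|B|\leq(3+8)+8$. If not, then $|A|+|B|\leq(3+4)+12$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-sym}]
The dimension of the space of symmetric maps is upper semicontinuous in $(F,W)$, and Grassmannians are proper. So it suffices to treat the Fermat quartic. There the diagonal torus acts on $R$. By the Borel fixed point theorem we may assume that $W$ is spanned by monomials. Likewise, in (3) it suffices to multiply by a monomial.

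A variable has rank $26$ on $R_3$. For a nonzero monomial $n$ of degree $4$ and a variable $x$, there are at least two cubic monomials $m$ not divisible by $x$ with $mn\neq0$. Indeed, $(x_0\cdots x_4)^2/n$ has degree at least $4$ in the other variables, with exponents at most $2$. This proves (3).

For (1) and (2), we may assume that $\beta$ has a weight $\chi\in\ZZ^5$. So it sends each monomial $m\in W$ to a multiple of $mx^\chi$, and to zero if this is not a monomial.

(1) If $\chi=0$, subtract a scalar so that $\beta$ kills some monomial of $W$. If $\chi\neq0$, some $\chi_i$ is negative, and $\beta$ kills the monomials of $W$ not divisible by $x_i$. These exist because $\dim W\geq22>14$. Let $B$ be the set of monomials of $W$ killed by $\beta$, and $A$ the set of images of the others. By symmetry $A\cdot B=0$, while $|A|+|B|=\dim W\geq22$. Lemma \ref{lem-monomial} gives $A=\varnothing$.

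(2) Suppose some $\chi_i$ is negative and $\beta(m)\neq0$. By the proof of (3), there is a monomial $m'\in W$ not divisible by $x_i$ with $m'\beta(m)\neq0$. But $\beta(m')=0$, contradicting symmetry. So we may assume $\beta(m)=c_m\,xm$ for a variable $x$. Then $c_m=c_{m'}$ whenever $xmm'\neq0$.

Subtract a multiple of $x$ so that $c_{m_0}=0$ for a squarefree $m_0\in W$ not divisible by $x$. Comparison with $m_0$ gives $c_m=0$ for all squarefree $m\in W$. A monomial $y^2z$ with $y,z\neq x$ can be compared with four squarefree monomials. A monomial $y^2x$ can be compared with six of the previous kind. As $W$ omits at most one monomial, all these coefficients vanish. The monomials with root $x$ are killed by $x$, so $\beta=0$.
\end{proof}

\end{document}
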